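\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\vol}{vol}

\title{Commensurability of isospectral flat tori}
\author{Claude}
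\date{Autonomous unpublished manuscript}
\subjclass[2020]{58J53, 11E45, 11E72, 17C20}
\keywords{flat tori, isospectrality, Jordan algebras, Galois cohomology}

\begin{document}

\begin{abstract}
We determine the dimensions in which the Laplace spectrum of a flat torus fixes
its commensurability class.  Isospectral flat tori of dimension at most seven
have a common finite cover, and so do isospectral closed flat manifolds of these
dimensions.  From dimension eight on, there are isospectral flat tori without a
common finite cover.  The proof attaches a Jordan algebra to an isospectral pair
and compares its two representations, first locally and then globally.  The
counterexamples come from the symmetry of the Dynkin diagram \(D_3\).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let \(T=\R^n/\Lambda\) be a flat torus.  We ask whether the eigenvalues of the
Laplacian determine \(T\) once we no longer distinguish between \(T\) and its
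finite covers.

\begin{definition}
A flat torus \(T\) is \emph{spectrally solitary} if it is commensurable with
every flat torus isospectral to it.
\end{definition}

Two closed Riemannian manifolds are \emph{isospectral} if their Laplacians have
the same eigenvalues with the same multiplicities.  They are
\emph{commensurable} if they have a common finite Riemannian cover.  For
\(\R^n/\Lambda\) and \(\R^n/\Lambda'\), this says that an orthogonal
transformation moves a finite index subgroup of \(\Lambda\) onto one of
\(\Lambda'\).

\subsection{Motivation}
Flat tori were the first manifolds shown not to be determined by their spectrum.
Milnor~\cite{Milnor} found a pair in dimension 16, Kneser~\cite{Kneser67} in
dimension 12, Kitaoka~\cite{Kitaoka} in dimension 8, and
Schiemann~\cite{Schiemann90} in dimension 4, where Conway and
Sloane~\cite{ConwaySloane} then gave a family with four real parameters.  In
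dimension at most three, isospectral flat tori are
isometric~\cite{Schiemann97}.

The pairs just listed are commensurable, as are all pairs obtained by Sunada's
method~\cite{Sunada85}.  This suggests asking whether the spectrum determines the
commensurability class; see~\cite[Section~1]{PRsurvey}.  For arithmetic locally
symmetric spaces of noncompact type, that question led to positive answers by
Reid~\cite{Reid} and Prasad--Rapinchuk~\cite{PR}, and to counterexamples by
Lubotzky--Samuels--Vishne~\cite{LSV}.  For flat tori, the answer is known to be
positive if the Gram matrix is rational.  To our knowledge, the case of real Gram
matrices was open in every dimension \(n\ge4\).  We settle it in all dimensions.

\begin{theorem}\label{thm:main}
All flat tori of dimension \(n\) are spectrally solitary if and only if
\(n\le7\).
\end{theorem}

\begin{corollary}\label{cor:flat}
Isospectral closed flat manifolds of dimension at most seven are commensurable.
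\end{corollary}

\subsection{Approach and methods}
Our local--global analysis resembles the work of Baumann and Kammeyer~\cite{BK} on simple
algebraic groups that are determined by their localizations.  They turn that
problem into the study of the fibers of a localization map in Galois cohomology
and examine these fibers type by type.  One cause of failure they single out is
that local information fixes a form only up to symmetries of the Dynkin diagram,
which produces what they call \emph{inner twins}.  In our setting, we have to
extract an algebraic structure over \(\Q\) from the spectrum.

Write a flat torus as \(T=(L,Q)\), where \(L\) is a lattice in a \(\Q\)-vector
space \(V\) and \(Q\) is a positive definite quadratic form on \(V_\R\).  The
\emph{rational rank} \(\rho\) of \(T\) is the dimension of the \(\Q\)-span of
\(Q(L)\subset\R\), that is, of the squared lengths of closed geodesics.  If
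\(T'=(L',Q')\) is isospectral to \(T\), it has the same span.  For a basis
\(t_1,\dots,t_\rho\) of this span, we have
\begin{equation}\label{eq:tuple}
Q=t_1q_1+\dots+t_\rho q_\rho,\qquad Q'=t_1q'_1+\dots+t_\rho q'_\rho
\end{equation}
with rational quadratic forms \(q_i\) on \(V\) and \(q_i'\) on \(V'\).  The tori
are commensurable precisely if the tuples \((q_i)\) and \((q_i')\) are
simultaneously equivalent over \(\Q\).  We call them \emph{locally commensurable}
if the tuples are simultaneously equivalent over \(\R\) and over every \(\Q_p\).

Let \(W\) be the \(\Q\)-span of the pairs \((q_i,q_i')\).  Since \(W_\R\)
contains \((Q,Q')\), some pair in \(W\) is positive definite.  We fix one and use
it as inner product \(\langle\ ,\,\rangle\) on \(V\) and on \(V'\).  Then \(W\)
becomes a space of self-adjoint elements of \(\End(V)\times\End(V')\) containing
\(1\).  Let \(J\) be the Jordan algebra generated by \(W\) under
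\(a\circ b=\frac12(ab+ba)\).  Let \(B\) be the associative algebra generated by
\(W\), equipped with the adjoint involution \(*\).  Our starting point is that
isospectrality spreads from \(W\) to all of \(J\).

\begin{theorem}\label{thm:jordan}
There is a bijection \(\varphi\colon L\to L'\) such that
\[ \langle x,ax\rangle=\langle\varphi(x),a\varphi(x)\rangle
   \quad\text{for all } x\in L \text{ and } a\in J. \]
In particular, every positive element of \(J_\R\) defines an isospectral pair of
flat tori.
\end{theorem}

It now suffices to find a \(B\)-linear isometry \(V\to V'\).  The obstruction
lies in the first Galois cohomology of unitary, orthogonal, and symplectic groups
over totally real fields.

\subsection{Criteria}
Two features of the pair can stand in the way of such an isometry.
\begin{enumerate}[label=(\Roman*)]
\item\label{item:spin} Some simple factor of \(J_\R\) is a spin factor of
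  dimension at least six.
\item\label{item:twin} Some simple factor of \(B\) is not a matrix algebra over
  its center, has orthogonal involution, and acts nontrivially on a summand of
  \(V\) of dimension at least eight.
\end{enumerate}
The first concerns local commensurability.  The second concerns the passage from
local to global, and it is the case in which inner twins occur
(Remark~\ref{rmk:twins}).

\begin{theorem}\label{thm:criteria}
Let \(T\) and \(T'\) be isospectral flat tori.  If \ref{item:spin} does not hold,
then \(T\) and \(T'\) are locally commensurable.  If neither \ref{item:spin} nor
\ref{item:twin} holds, then they are commensurable.
\end{theorem}

Each of the two features needs eight dimensions.  This is where the bound in
Theorem~\ref{thm:main} comes from.

\subsection{Illustration in dimension eight}
The spin factor of dimension six is \(\Herm_2(\HH)\).  The associated group
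\(\SL_2(\HH)\cong\Spin(5,1)\) has two half-spin representations of real dimension
eight, which the diagram symmetry interchanges.  The spectrum does not tell them
apart.  Let \(\OO\subset\HH\) be the Hurwitz order.  For \(\alpha,\beta>0\) and
\(\tau\in\HH\) with \(|\tau|^2<\alpha\beta\), let \(T(\alpha,\beta,\tau)\) be the
torus given by the lattice \(\OO^2\) and the form
\[ \alpha|x|^2+\beta|y|^2+2\re(\overline\tau\,x\overline y). \]

\begin{theorem}\label{thm:eight}
The tori \(T(\alpha,\beta,\tau)\) and \(T(\alpha,\beta,\overline\tau)\) are
isospectral.  If \(\alpha\), \(\beta\), and the four coordinates of \(\tau\) are
linearly independent over \(\Q\), then they are not commensurable, and not even
locally commensurable.
\end{theorem}

One may take \(\alpha=5\), \(\beta=5\sqrt2\), and
\(\tau=\sqrt3+\sqrt5\,i+\sqrt7\,j+\sqrt{11}\,k\).

\subsection{Results}
Besides Theorem~\ref{thm:main}, we obtain two statements in arbitrary dimension.

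\begin{theorem}\label{thm:rank}
A flat torus of rational rank at most two is spectrally solitary.  Isospectral
flat tori of rational rank at most five are locally commensurable, and the bound
five is optimal.
\end{theorem}

For instance, every flat torus whose Gram matrix has entries in a real quadratic
field is spectrally solitary.

\begin{theorem}\label{thm:many}
If \(n\ge8r\), then there are \(2^r\) flat tori of dimension \(n\) that are
isospectral and pairwise not commensurable.
\end{theorem}

We do not decide whether isospectral flat tori can be locally commensurable
without being commensurable.  Accordingly, the least rational rank of a torus
that is not spectrally solitary is only shown to lie between three and six.

\subsection{Relation to previous work}
With~\cite{BK} we share the local--global viewpoint described above, but none of the theorems.  The
case \(\rho=1\) of Theorem~\ref{thm:rank} is classical.  As we recall it, both
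this case and the question for real forms go back to Kitaoka~\cite{Kitaoka}; we
have not been able to check that attribution.  Reading local invariants off a
theta series by Gauss sums is explained in~\cite{Conway}, and
Section~\ref{section:local} extends that method.  Rational linear families of
isospectral pairs appear in the work of Wolpert~\cite{Wolpert} and
Schiemann~\cite{Schiemann97}.  The connection between Jordan algebras and linear
spaces of symmetric matrices whose inverses again form a linear space is known
from statistics~\cite{Jensen}.  Gordon~\cite{Gordon} used the two inequivalent
quaternionic Clifford modules to construct isospectral nilmanifolds.  The count
in Lemma~\ref{lem:count} is of a kind familiar from quaternionic modular
forms~\cite{Krieg}, and we claim no novelty for it.

\subsection{Outline}
Section~\ref{section:tuples} translates the problem into quadratic forms.
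Section~\ref{section:jordan} proves Theorem~\ref{thm:jordan}, and
Section~\ref{section:modules} sets up the cohomology classes to be studied.
Sections~\ref{section:local} and~\ref{section:global} prove the two halves of
Theorem~\ref{thm:criteria}.  Section~\ref{section:eight} contains the
counterexamples.  Section~\ref{section:special} derives the remaining statements.

\section{Flat tori as tuples of quadratic forms}\label{section:tuples}

This section records the dictionary between flat tori and quadratic forms and
reduces flat manifolds to tori.  The dual of \(T=(L,Q)\) is the torus
\((L^*,Q^{-1})\), and the eigenvalues of \(T\) are the numbers
\(4\pi^2Q^{-1}(\xi)\) for \(\xi\in L^*\).

\begin{lemma}\label{lem:poisson}
Two flat tori \((L,Q)\) and \((L',Q')\) are isospectral if and only if there is a
bijection \(\varphi\colon L\to L'\) with \(Q'\circ\varphi=Q\).  They are
isospectral if and only if their duals are.
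\end{lemma}

\begin{proof}
Poisson summation gives
\[ \sum_{x\in L}e^{-\pi sQ(x)}
   =\vol(T)^{-1}s^{-n/2}\sum_{\xi\in L^*}e^{-\pi Q^{-1}(\xi)/s}. \]
The left sum tends to \(1\) as \(s\to\infty\), and the right sum tends to \(1\)
as \(s\to0\).  So either sum determines \(n\), \(\vol(T)\), and the other sum.
Each sum carries the same information as the multiset of its exponents.
\end{proof}

A common finite cover of \(T\) and \(T'\) gives a linear isometry
\(g\colon(V_\R,Q)\to(V_\R',Q')\) that identifies finite index subgroups of \(L\)
and \(L'\), and conversely.  So the tori are commensurable if and only if
\(Q'\circ g=Q\) for a \(\Q\)-linear isomorphism \(g\colon V\to V'\).  As the
\(t_i\) in~\eqref{eq:tuple} are linearly independent, this means
\(q_i'\circ g=q_i\) for all \(i\).

A closed flat manifold is finitely covered by the torus of its translation
lattice.  The following fact is due to Sunada~\cite{Sunada78}.

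\begin{proposition}\label{prop:sunada}
If two closed flat manifolds are isospectral, then so are the tori of their
translation lattices.
\end{proposition}

\begin{proof}
Let \(M=\Gamma\backslash\R^n\) have translation lattice \(\Lambda\).  Write the
heat trace of \(M\) as a sum over \(\Gamma\), and group the terms by the cosets
of \(\Lambda\).  The trivial coset contributes
\[ \vol(M)(4\pi t)^{-n/2}\sum_{\lambda\in\Lambda}e^{-|\lambda|^2/4t}. \]
The coset of \(x\mapsto Ax+b\) with \(A\ne1\) contributes a constant multiple of
\(t^{-d/2}\sum_\mu e^{-|\mu|^2/4t}\).  Here \(d=\dim\ker(A-1)<n\), and \(\mu\)
runs through the orthogonal projection of \(b+\Lambda\) to \(\ker(A-1)\), which
is a translate of a lattice.  Letting \(t\to0\), the coefficients of the
functions \(t^{-d/2}e^{-\ell/4t}\) can be read off successively in order of
increasing \(\ell\).  Hence the spectrum determines the multiset of the
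\(|\lambda|^2\), and Lemma~\ref{lem:poisson} applies.
\end{proof}

\section{The Jordan algebra of an isospectral pair}\label{section:jordan}

Here we prove Theorem~\ref{thm:jordan} by passing to the dual tori and back.  Let
\(\Sigma\) be the \(\Q\)-space of self-adjoint elements of
\(\End(V)\times\End(V')\).  An element \(a\in\Sigma_\R\) stands for the pair of
forms \(\langle x,ax\rangle\) on \(V_\R\) and \(V'_\R\).

\begin{definition}
A \(\Q\)-subspace \(U\subset\Sigma\) is \emph{matched} on \((L,L')\) if there is
a bijection \(\varphi\colon L\to L'\) with
\(\langle x,ax\rangle=\langle\varphi(x),a\varphi(x)\rangle\) for all \(x\in L\)
and \(a\in U\).
\end{definition}

For a fixed \(\varphi\), these identities are linear equations in \(a\) with
rational coefficients.  So by Lemma~\ref{lem:poisson}, a positive
\(a\in\Sigma_\R\) defines isospectral tori on \((L,L')\) if and only if
\(a\in U_\R\) for some matched subspace \(U\).  The space \(W\) is matched
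because the \(t_i\) are linearly independent.

Let \(L^\sharp\subset V\) and \(L'^\sharp\subset V'\) be the dual lattices with
respect to \(\langle\ ,\,\rangle\).  The duals of the tori defined by \(a\) on
\((L,L')\) are the tori defined by \(a^{-1}\) on \((L^\sharp,L'^\sharp)\).

\begin{lemma}\label{lem:dual}
Suppose \(U\) contains \(1\) and is matched on \((L,L')\).  Then there is a
subspace \(U^\sharp\), matched on \((L^\sharp,L'^\sharp)\), that contains all
powers \(a^k\) with \(a\in U\) and \(k\ge0\).
\end{lemma}

\begin{proof}
The positive elements form a nonempty open subset \(U^+\subset U_\R\).  For each
\(a\in U^+\), Lemma~\ref{lem:poisson} shows that \(a^{-1}\) lies in the real span
of a subspace matched on \((L^\sharp,L'^\sharp)\).  There are only countably many
\(\Q\)-subspaces of \(\Sigma\).  So one matched subspace \(U^\sharp\) satisfies
\(a^{-1}\in U^\sharp_\R\) for all \(a\) in a subset of \(U^+\) of positive
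measure.  This condition is the vanishing of finitely many rational functions on
\(U_\R\), so it holds on all of \(U^+\).  For \(a\in U\) and small real
\(\varepsilon\), we get
\[ (1-\varepsilon a)^{-1}=\sum_{k\ge0}\varepsilon^ka^k\in U^\sharp_\R. \]
Therefore each \(a^k\) lies in \(U^\sharp_\R\cap\Sigma=U^\sharp\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jordan}]
Among the subspaces that contain \(W\) and are matched on \((L,L')\), let \(U\)
have maximal dimension.  Apply Lemma~\ref{lem:dual} to \(U\) and then to
\(U^\sharp\).  Since \(L^{\sharp\sharp}=L\) and \(L'^{\sharp\sharp}=L'\), we
obtain \(U\subset U^\sharp\subset U^{\sharp\sharp}\) with \(U^{\sharp\sharp}\)
matched on \((L,L')\).  By maximality, the three spaces are equal.  So \(U\) is
closed under squaring, and hence under the Jordan product.  Thus \(J\subset U\).
\end{proof}

We fix \(\varphi\) as in the theorem from now on.  If \(a\in J_\R\) vanishes on
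\(V_\R\), then its quadratic form vanishes on \(L'\), so \(a=0\).  Hence \(J_\R\)
acts faithfully on \(V_\R\).

\section{Reduction to hermitian modules}\label{section:modules}

In this section, we compare \(J\) with \(B\) and express the existence of a
\(B\)-linear isometry in Galois cohomology.

Being an algebra of self-adjoint operators, \(J_\R\) is a Euclidean Jordan
algebra.  We use two standard results; see \cite[Chapters III and V]{FK} and
\cite[Chapters III and VII]{Jacobson}.
\begin{enumerate}[label=(\alph*)]
\item\label{fact:jnw} The algebra \(J_\R\) is a product of simple ones.  Each
  factor is isomorphic to \(\R\), to \(\Herm_r(K)\) with \(r\ge3\) and
  \(K\in\{\R,\C,\HH\}\), or to a spin factor \(\R\oplus\R^m\) with \(m\ge2\).
  The Albert algebra is absent because it does not embed in an associative
  algebra.
\item\label{fact:envelope} For \(r\ge3\), the universal unital associative
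  envelope of \(\Herm_r(K)\) is the real algebra \(M_r(K)\).  The envelope of
  \(\R\oplus\R^m\) is the Clifford algebra on \(m\) anticommuting generators of
  square \(1\).  For \(m=2,3,4\), this is \(M_2(\R)\), \(M_2(\C)\), \(M_2(\HH)\).
\end{enumerate}
For \(m=2,3\), the spin factor is \(\Herm_2(\R)\), \(\Herm_2(\C)\) inside its
envelope.  For \(m=4\), it is a hyperplane in \(\Herm_2(\HH)\).

\emph{From here until the end of Section~\ref{section:global}, we assume that
\ref{item:spin} does not hold.}

\begin{lemma}\label{lem:envelope}
The algebra \(B\) is semisimple and its central idempotents lie in \(J\).  If
\(B_0\) is a simple factor of \(B\) on which \(*\) is not symplectic, then every
self-adjoint element of \(B_0\) lies in \(J\).
\end{lemma}

\begin{proof}
Write \(J_\R=\prod J_i\) with \(J_i\) simple with unit \(e_i\).  The \(e_i\) are
orthogonal idempotents of \(B_\R\), and \(J_i\subset e_iB_\R e_i\).  So
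\(B_\R=\prod B_i\), where \(B_i\) is generated by \(J_i\).  By \ref{fact:jnw},
\ref{fact:envelope}, and our assumption, the envelope of \(J_i\) is a simple
algebra \(M_r(K)\).  Its nonzero quotient \(B_i\) is thus equal to \(M_r(K)\).
Both \(*\) and conjugate transposition fix the generating set \(J_i\) pointwise,
so they agree on \(B_i\).

It follows that \(B\) is semisimple.  Its central idempotents are sums of some
\(e_i\), so they lie in \(J_\R\cap B=J\).  Conjugate transposition on
\(M_r(\HH)\) is symplectic.  So if \(*\) is not symplectic on \(B_0\), then every
factor \(B_i\) of \(B_0\otimes\R\) has \(K=\R\) or \(K=\C\).  In these cases,
\(J_i\) is the whole self-adjoint part of \(B_i\).
\end{proof}

Fix a simple factor \(B_0=e_0B\), and set \(V_0=e_0V\) and \(V_0'=e_0V'\).  The
spaces \(V\) and \(V'\) are the orthogonal sums of these pieces, so we may treat
one factor at a time.  Let \(Z\) be the center of \(B_0\), and let \(F\subset Z\)
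be the fixed field of \(*\).  As \(F\) consists of self-adjoint operators, it is
totally real.

\begin{lemma}\label{lem:module}
The bijection \(\varphi\) maps \(L\cap V_0\) onto \(L'\cap V_0'\), and the
\(B_0\)-modules \(V_0\) and \(V_0'\) are isomorphic.
\end{lemma}

\begin{proof}
A vector \(x\) lies in \(V_0\) if and only if \(\langle x,(1-e_0)x\rangle=0\),
and likewise for \(V_0'\).  Since \(1-e_0\in J\), the first claim follows.  The
map \(\varphi\) preserves \(\langle x,x\rangle\), so counting lattice points in
large balls gives \(\dim V_0=\dim V_0'\).  A module over a simple algebra is
determined by its dimension.
\end{proof}

Let \(C=\End_{B_0}(V_0)\), with the adjoint involution \(*\).  This is a central
simple \(Z\)-algebra, Brauer equivalent to the opposite of \(B_0\).  If
\(Z\ne F\), both involutions are unitary.  If \(Z=F\), their tensor product is
the adjoint involution of a symmetric \(F\)-bilinear form on \(V_0\), so they are
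both orthogonal or both symplectic.

Pull back the inner product of \(V_0'\) along a module isomorphism
\(V_0\to V_0'\).  The result has the form \(\langle x,cy\rangle\) for a positive
self-adjoint \(c\in C\).  There is a \(B_0\)-linear isometry \(V_0\to V_0'\) if
and only if \(c=g^*g\) for some \(g\in C^\times\), and the same holds over each
completion \(F_v\).  In other words, \(c\) defines a class \([c]\) in the domain
of the localization map
\begin{equation}\label{eq:loc}
H^1(F,\mathbf U)\longrightarrow\prod_vH^1(F_v,\mathbf U),\qquad
\mathbf U=\{g\in C: g^*g=1\},
\end{equation}
and our task is to show that this class is trivial.

\section{Local isomorphism}\label{section:local}

We now show that \([c]\) lies in the kernel of~\eqref{eq:loc}.  Fix a prime \(p\)
and a nontrivial character \(\psi\) of \(\Q_p\).  We give \(L_p=L\otimes\Z_p\)
and \(L_p'\) their Haar probability measures.

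\begin{lemma}\label{lem:gauss}
For all \(a\in J\otimes\Q_p\), we have
\[ \int_{L_p}\psi(\langle x,ax\rang)\,dx
   =\int_{L'_p}\psi(\langle x,ax\rangle)\,dx. \]
\end{lemma}

\begin{proof}
Consider the quadratic map \(x\mapsto(a\mapsto\langle x,ax\rangle)\) with values
in the dual space of \(J\).  Choose a lattice \(M\) in that space containing the
values on \(L\) and on \(L'\).  The value at \(x\) modulo \(p^kM\) depends only
on \(x\) modulo \(p^kL\).  So for each residue class in \(M/p^kM\), the measure
of its preimage in \(L_p\) is the limit, as \(R\to\infty\), of the proportion of
vectors \(x\in L\) with \(\langle x,x\rangle\le R\) that map to this class.  By
Theorem~\ref{thm:jordan}, these proportions are the same for \(L\) and \(L'\).
Hence the two image measures on \(M\otimes\Z_p\) agree.  The integrals are their
Fourier transforms at \(a\).
\end{proof}

Let \(E/\Q_p\) be finite and put \(\psi_E=\psi\circ\Tr_{E/\Q_p}\).  We recall the
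Weil index \(\gamma(h)\) of a nondegenerate quadratic form \(h\) over
\(E\)~\cite[Chapter~II]{Weil}.  It has absolute value one, and
\(\int_\Lambda\psi_E(h(x))\,dx\) is a positive multiple of \(\gamma(h)\) for
every sufficiently large compact open subgroup \(\Lambda\).  It is a character of
the Witt group of \(E\), and
\(\gamma(\langle1,-a\rangle\otimes\langle1,-b\rangle)\) is the Hilbert symbol
\((a,b)\).

\begin{lemma}\label{lem:weil}
Let \(h\) and \(h'\) be nondegenerate quadratic forms over \(E\) of equal
dimension.  If \(\gamma(\alpha h)=\gamma(\alpha h')\) for all
\(\alpha\in E^\times\), then \(h\cong h'\).
\end{lemma}

\begin{proof}
Let \(I\) be the fundamental ideal of the Witt ring.  Then \(I^3=0\), and the
only nonzero element of \(I^2\) is the norm form of the quaternion division
algebra.  Let \(d\) be the signed discriminant of \(w=h-h'\in I\).  Since
\(w\equiv\langle1,-d\rangle\) modulo \(I^2\), we have
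\[ (\alpha,d)=\gamma(\langle1,-\alpha\rangle\otimes w)
   =\gamma(w)\gamma(\alpha w)^{-1}=1 \]
for all \(\alpha\).  So \(d\) is a square and \(w\in I^2\).  Now \(\gamma(w)=1\)
forces \(w=0\).
\end{proof}

\begin{proposition}\label{prop:local}
The class \([c]\) is trivial at every place \(v\) of \(F\).
\end{proposition}

\begin{proof}
We write a subscript \(v\) for \(\otimes_FF_v\).  If \(v\) is real, then \(c\) is
positive and has a self-adjoint square root in \(C_v\).  Let \(v\) lie over the
prime \(p\).  There are four cases.

\emph{Case 1: \(*\) is symplectic.}  Then \(\mathbf U\) is semisimple and simply
connected, so \(H^1(F_v,\mathbf U)\) is trivial~\cite[Chapter~IV]{KneserTata}.

\emph{Case 2: \(*\) is unitary and \(v\) splits in \(Z\).}  Then
\(C_v=C_1\times C_1^{\mathrm{op}}\) with the exchange involution.  We have
\(c=(c_1,c_1)=g^*g\) for \(g=(c_1,1)\).

\emph{Case 3: \(*\) is not symplectic, \(Z_v\) is a field, and \(B_{0,v}\) is a
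matrix algebra over \(Z_v\).}  This includes all remaining unitary cases, since a
central simple algebra over a \(p\)-adic field with a unitary involution is
split~\cite[Chapter~10, \S2]{Scharlau}.  The involution is adjoint to a symmetric
or hermitian form.  Orthogonal projection onto an anisotropic line is a
self-adjoint idempotent \(e\in B_{0,v}\) with \(eB_{0,v}e=Z_ve\).  Define a
nondegenerate quadratic form \(h\) over \(F_v\) on \(eV_{0,v}\) by
\[ \langle x,\alpha x\rangle=\Tr_{F_v/\Q_p}(\alpha h(x))
   \quad\text{for all }\alpha\in F_v, \]
and define \(h'\) on \(eV'_{0,v}\) in the same way.  These forms have equal
dimension by Lemma~\ref{lem:module}.

Let \(\alpha\in F_v^\times\).  By Lemma~\ref{lem:envelope}, the self-adjoint
element \(a=p^{-2k}\alpha e\) lies in \(J\otimes\Q_p\).  For this \(a\), the left
integral in Lemma~\ref{lem:gauss} is a positive multiple of the integral of
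\(\psi_{F_v}(\alpha h(x))\) over the compact open subgroup \(p^{-k}eL_p\) of
\(eV_{0,v}\).  The same holds on the right.  Taking \(k\) large, we find
\(\gamma(\alpha h)=\gamma(\alpha h')\).  So \(h\cong h'\) by
Lemma~\ref{lem:weil}.

If \(Z_v\ne F_v\), then \(h\) and \(h'\) are the quadratic forms of hermitian
forms over \(Z_v\).  By Jacobson's theorem, hermitian forms with isometric
quadratic forms are isometric~\cite[Chapter~10, \S1]{Scharlau}.  So in either
case there is a \(Z_v\)-linear isometry \(g_0\colon eV_{0,v}\to eV'_{0,v}\).

As \(B_{0,v}\) is simple, \(eV_{0,v}\) generates the module \(V_{0,v}\).  We
extend \(g_0\) by
\[ g\Bigl(\sum b_jx_j\Bigr)=\sum b_j\,g_0(x_j),\qquad
   b_j\in B_{0,v},\quad x_j\in eV_{0,v}. \]
For \(x,y\in eV_{0,v}\), we have
\(\langle bx,b'y\rangle=\langle x,eb^*b'ey\rangle\) with \(eb^*b'e\in Z_ve\).  So
the formula preserves inner products.  By nondegeneracy, \(g\) is well-defined,
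and it is a \(B_{0,v}\)-linear isometry onto \(V'_{0,v}\).

\emph{Case 4: \(*\) is orthogonal and \(B_{0,v}\) is not split.}  By Case~3, we
have \(c=g^*g\) in \(C_w\) for almost all places \(w\).  So \(\Nrd(c)\in F\) is a
square at almost all places, and hence a square in \(F\).  The algebra \(C_v\) is
a matrix algebra over the quaternion division algebra, and \(1\) and \(c\)
correspond to two skew-hermitian forms over that division algebra.  They have the
same dimension, and their determinants differ by the square \(\Nrd(c)\).  By
Tsukamoto's theorem, these two invariants classify such forms over a \(p\)-adic
field~\cite[Chapter~10, \S3]{Scharlau}.  So \([c]\) is trivial at \(v\).
\end{proof}

Summing over all simple factors and all places above a given place of \(\Q\), we
obtain \(B\)-linear isometries from \(V\) to \(V'\) over \(\R\) and over every
\(\Q_p\).  Since \(W\subset B\), they carry the tuple \((q_i)\) to \((q_i')\).
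This proves the first assertion of Theorem~\ref{thm:criteria}.

\section{Global isomorphism and inner twins}\label{section:global}

It remains to descend from the completions to \(F\).  We use the Hasse principle
for hermitian forms in the following form; see \cite[Chapter~V]{KneserTata} and
\cite[Chapter~10]{Scharlau}.  \emph{The map~\eqref{eq:loc} has trivial kernel if
\(*\) is unitary, if \(*\) is symplectic, or if \(*\) is orthogonal and \(C\) is
a matrix algebra over \(F\).}  The first case is due to Landherr, and the last is
the Hasse--Minkowski theorem.

\begin{proof}[Proof of Theorem~\ref{thm:criteria}]
Assume that neither \ref{item:spin} nor \ref{item:twin} holds.  We need a
\(B_0\)-linear isometry \(V_0\to V_0'\) for each simple factor \(B_0\).
Proposition~\ref{prop:local} and the Hasse principle provide one, unless \(*\) is
orthogonal and \(B_0\) is not split.

In that case, \(B_0=M_s(D)\) for a noncommutative division algebra \(D\), and
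\(\dim_\Q V_0\) is a multiple of \(s\dim_\Q D\ge4s\).  As \ref{item:twin} does
not hold, we have \(\dim_\Q V_0\le7\).  So \(B_0=D\), and both \(V_0\) and
\(V_0'\) have dimension one over \(D\).  Choose a nonzero \(x\in L\cap V_0\), and
put \(x'=\varphi(x)\).  By Lemma~\ref{lem:module}, this is a nonzero vector of
\(V_0'\), so \(bx\mapsto bx'\) is a module isomorphism.  For \(b\in B_0\),
Lemma~\ref{lem:envelope} gives \(b^*b\in J\).  Hence
\[ \langle bx,bx\rangle=\langle x,b^*bx\rangle
   =\langle x',b^*bx'\rangle=\langle bx',bx'\rangle, \]
and the isomorphism is an isometry.

The sum of these isometries is a \(B\)-linear isometry \(V\to V'\).  It carries
\((q_i)\) to \((q_i')\), so the tori are commensurable.
\end{proof}

\begin{remark}\label{rmk:twins}
In the situation of \ref{item:twin}, the group \(\mathbf U\) is an orthogonal
group whose identity component has type \(D_m\).  Its second component induces
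the diagram symmetry.  At a finite place where \(D\) ramifies, that component has
no rational point.  The symmetry then identifies two different classes of
\(H^1(F_v,\mathbf U^0)\) in \(H^1(F_v,\mathbf U)\).  These are the counterparts
of the inner twins of~\cite{BK}.  Locally, one may choose between the twins at
each place independently, while globally only a simultaneous exchange is
available.  This is Kneser's classical failure of the Hasse principle for
skew-hermitian forms~\cite[Chapter~10, \S4]{Scharlau}.  It occurs already for
modules of dimension one, which is why the proof treats them with a lattice
vector rather than with local invariants.
\end{remark}

\section{The two half-spin modules}\label{section:eight}

This section proves Theorems~\ref{thm:eight} and~\ref{thm:many}.  The Hurwitz
order \(\OO\) is stable under conjugation, satisfies \(\OO\cap\R=\Z\), and is
Euclidean.  Let \(\mathcal H\) be the lattice of matrices
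\[ G=\begin{pmatrix}a&c\\ \overline c&b\end{pmatrix},\qquad
   a,b\in\Z,\quad c\in\OO. \]
Transposition \(G\mapsto G^t\) replaces \(c\) with \(\overline c\).  For a column
\(u\in\OO^2\) with entries \(x,y\), the matrix \(uu^*\in\mathcal H\) has
\(a=|x|^2\), \(b=|y|^2\), and \(c=x\overline y\).  Let \(r(G)\) be the number of
\(u\in\OO^2\) with \(uu^*=G\).

\begin{lemma}\label{lem:count}
For all \(G\in\mathcal H\), we have \(r(G)=r(G^t)\).
\end{lemma}

\begin{proof}
Both numbers vanish unless \(a,b\ge0\) and \(ab=|c|^2\).  Assume these conditions
and \(G\ne0\).  Let \(m(G)\) be the largest integer \(m\) with
\(G\in m\mathcal H\).  We claim that
\[ r(G)=\#\{z\in\OO:|z|^2=m(G)\}. \]
Since \(m(G)=m(G^t)\), this will prove the lemma.

The group \(\GL_2(\OO)\) acts on \(\mathcal H\) by \(G\mapsto gGg^*\), and this
action preserves both \(r\) and \(m\).  After swapping the coordinates if
necessary, we have \(a>0\).  Then \(aG=ww^*\) for the column \(w\) with entries
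\(a,\overline c\).  By the Euclidean algorithm, some \(g\in\GL_2(\OO)\) makes the
second entry of \(gw\) zero.  So \(gGg^*\) is diagonal with entries \(m(G)\) and
\(0\).  For this matrix, the claim is clear.
\end{proof}

\begin{lemma}\label{lem:inequivalent}
There is no \(\R\)-linear map \(\HH^2\to\HH^2\), \((x,y)\mapsto(x',y')\), with
\[ |x'|^2=|x|^2,\qquad |y'|^2=|y|^2,\qquad y'\,\overline{x'}=x\overline y. \]
\end{lemma}

\begin{proof}
The first two equations show that \(x'=g_1(x)\) and \(y'=g_2(y)\) for linear
isometries \(g_1\) and \(g_2\) of \(\HH\).  Put \(z=g_1(1)\), so that \(|z|=1\).
The third equation at \(x=y=1\) gives \(g_2(1)=z\).  At \(y=1\), it then gives
\(g_1(x)=\overline xz\), and at \(x=1\), it gives \(g_2(y)=\overline yz\).  So it
reads \(\overline yx=x\overline y\) for all \(x,y\in\HH\), which is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eight}]
The two forms are positive definite because \(|\tau|^2<\alpha\beta\).  Define
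\[ \ell(G)=\alpha a+\beta b+2\re(\overline\tau c). \]
The form of \(T(\alpha,\beta,\tau)\) is \(\ell(uu^*)\).  As
\(\re(\tau c)=\re(\overline\tau\,\overline c)\), the form of
\(T(\alpha,\beta,\overline\tau)\) is \(\ell((uu^*)^t)\).  By
Lemma~\ref{lem:count}, the two forms take the same values on \(\OO^2\) with the
same multiplicities.  So the tori are isospectral by Lemma~\ref{lem:poisson}.

Suppose the six parameters are linearly independent.  Then the rational rank is
six.  With respect to the basis given by \(\alpha\), \(\beta\), and the
coordinates of \(2\tau\), the tuples in~\eqref{eq:tuple} are
\((|x|^2,|y|^2,x\overline y)\) and \((|x|^2,|y|^2,y\overline x)\).  By
Lemma~\ref{lem:inequivalent}, they are not equivalent over \(\R\), and hence not
over \(\Q\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Choose parameters \((\alpha_j,\beta_j,\tau_j)\) for \(1\le j\le r\) and a number
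\(s>0\) such that all \(6r+1\) real numbers involved are linearly independent
over \(\Q\).  For each \(j\), pick either \(T(\alpha_j,\beta_j,\tau_j)\) or
\(T(\alpha_j,\beta_j,\overline{\tau_j})\).  Form the Riemannian product of these
tori and the torus \((\Z^{n-8r},s|\cdot|^2)\).  The \(2^r\) products are
isospectral.

A commensurability between two of them preserves the rational forms that occur as
coefficients of the \(\alpha_j\), the \(\beta_j\), and \(s\).  Each factor is the
common zero set of those forms that belong to the other factors.  So the
commensurability respects the factors.  By Theorem~\ref{thm:eight}, the two
choices agree for every \(j\).
\end{proof}

\section{Special cases}\label{section:special}

We conclude by checking \ref{item:spin} and \ref{item:twin} in small dimension
and in small rational rank.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(T\) and \(T'\) be isospectral of dimension \(n\le7\).  Then
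\ref{item:twin} is impossible.  Suppose \(J_\R\) has a spin factor of dimension
at least six.  As \(J_\R\) acts faithfully on \(V_\R\), this factor provides four
anticommuting involutions of a nonzero subspace of \(V_\R\).  They make the
subspace a module over \(M_2(\HH)\), so its dimension is at least eight.  Hence
\ref{item:spin} is impossible too, and \(T\) is commensurable with \(T'\) by
Theorem~\ref{thm:criteria}.  For \(n\ge8\), Theorem~\ref{thm:many} with \(r=1\)
gives a torus that is not spectrally solitary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flat}]
By Proposition~\ref{prop:sunada}, the two manifolds are finitely covered by
isospectral flat tori.  These are commensurable by Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
The algebra \(J\) is generated by the space \(W\), which contains \(1\) and has
dimension at most \(\rho\).  In a spin factor, every linear subspace containing
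the unit is a subalgebra.  So a spin factor that is a quotient of \(J_\R\) has
dimension at most \(\rho\).  For \(\rho\le5\), this excludes \ref{item:spin}, and
the tori are locally commensurable by Theorem~\ref{thm:criteria}.  For
\(\rho\le2\), the algebra \(B\) is generated by \(1\) and a single further
element.  It is therefore commutative, which also excludes \ref{item:twin}.
Finally, the tori of Theorem~\ref{thm:eight} have rational rank six and are not
locally commensurable.
\end{proof}

\end{document}
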